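\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\dz}{\,|dz|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{The left tail of the maximum of the two-dimensional\\ discrete Gaussian Free Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M_N$ be the maximum of the discrete Gaussian Free Field with zero boundary conditions on $ND\cap\Z^2$, where $D\subseteq\R^2$ is a bounded Lipschitz domain, and let $m_N$ be its usual centring. We prove that, whenever $\lambda\to\infty$ and $m_N-\lambda\to\infty$,
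\begin{equation*}
-\log\P(M_N\le m_N-\lambda)=(\sigma+o(1))\,|\partial D|\,\Big(1-\frac{\lambda}{m_N}\Big)^{-3/8}e^{\sqrt{\pi/8}\,\lambda},
\end{equation*}
where $|\partial D|$ is the perimeter and $\sigma\in(0,\infty)$ is a non-explicit constant independent of $D$. In particular, this identifies the exponent in the doubly exponential left tail, a problem posed by Ding and Zeitouni.

As an application we show that, conditionally on this event, the position of the maximum is asymptotically uniform on $\partial D$. We also find the small deviations of the total mass of the critical Liouville measure. For fractal domains such as the Koch snowflake we determine the logarithm of the left tail up to constant factors, and the exponent is then multiplied by the dimension of the boundary.

The proof adapts to a boundary layer the approximate subadditivity argument that Hofstetter and Zeitouni developed for the hierarchical Liouville model.
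\end{abstract}

\section{Introduction}

\subsection{Model and main results}

This paper concerns the planar discrete Gaussian Free Field on the rare event that its maximum is far below its typical value. For a finite set $V\subseteq\Z^2$, let $G^V(x,y)$ be the expected number of visits to $y$ of a simple random walk started at $x$ and killed when it leaves $V$. The Gaussian Free Field on $V$ is the centred Gaussian field $(h^V_x)_{x\in\Z^2}$ with covariance $G^V$. It vanishes outside $V$.

For a non-empty bounded open set $D\subseteq\R^2$ and $N\in\N$, let $D_N$ be any set with
\begin{equation}
\label{eq:DN}
\{x\in\Z^2\colon \dist(x,\R^2\setminus ND)>2\}\subseteq D_N\subseteq ND\cap\Z^2 .
\end{equation}
We write $h=h^{D_N}$ and $M_N=\max_{x\in D_N}h_x$, and we denote by $X_N$ the almost surely unique point where the maximum is attained. We also set
\begin{equation}
\label{eq:constants}
\alpha=\sqrt{2\pi},\qquad \beta=\frac{\alpha}{4}=\sqrt{\frac{\pi}{8}},\qquad
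m_r=\frac1\beta\Big(\log r-\frac38\log\log r\Big)\quad\text{for real } r\ge3 .
\end{equation}

For the square $D=(0,1)^2$, the sequence $M_N-m_N$ is tight \cite{BZ} and converges in law \cite{BDZ}. Ding \cite{Ding} proved that its left tail is doubly exponential: there are constants $c,C>0$ such that
\begin{equation}
\label{eq:ding}
c\,e^{-Ce^{C\lambda}}\le\P(M_N\le m_N-\lambda)\le C\,e^{-ce^{c\lambda}},\qquad 0\le\lambda\le(\log N)^{2/3}.
\end{equation}
Ding and Zeitouni then showed that the right tail is of order $\lambda e^{-\alpha\lambda}$, and listed the exponent in the left tail among their open problems \cite[Section 1]{DZ}. We determine this exponent, together with the full first order asymptotics of the logarithm of the probability.

It is convenient to write the level $m_N-\lambda$ as $m_\ell$, the typical maximum in a box of side length $\ell$. We work in the regime
\begin{equation}
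\label{eq:regime}
\ell\to\infty\qquad\text{and}\qquad N/\ell\to\infty .
\end{equation}
Limits in this regime are taken along arbitrary sequences of pairs $(N,\ell)$ with these two properties. A Lipschitz domain is a connected open set which, near each boundary point and after a rotation, is the region above the graph of a Lipschitz function. We write $|dz|$ for arc length on $\partial D$ and $|\partial D|$ for its total mass. Our main result allows for a level which varies in space.

\begin{theorem}
\label{thm:main}
There is a constant $\sigma\in(0,\infty)$ such that, for every bounded Lipschitz domain $D$ and every continuous $f\colon\overline D\to\R$, in the regime \eqref{eq:regime},
\begin{equation}
\label{eq:main}
-\frac{\ell}{N}\log\P\big(h_x\le m_\ell+f(x/N)\text{ for all }x\in D_N\big)\to\sigma\int_{\partial D}e^{-\beta f(z)}\dz .
\end{equation}
In particular, if $\lambda\to\infty$ and $m_N-\lambda\to\infty$, then
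\begin{equation}
\label{eq:main-lambda}
-\log\P(M_N\le m_N-\lambda)=(\sigma+o(1))\,|\partial D|\,\Big(1-\frac{\lambda}{m_N}\Big)^{-3/8}e^{\beta\lambda}.
\end{equation}
\end{theorem}

To pass from \eqref{eq:main} to \eqref{eq:main-lambda}, take $f=0$ and define $\ell$ by $m_\ell=m_N-\lambda$. Then $\ell\to\infty$,
\begin{equation}
\label{eq:ell-lambda}
\frac N\ell=e^{\beta\lambda}\Big(\frac{\log N}{\log\ell}\Big)^{3/8},\qquad\text{and}\qquad \frac{\log\ell}{\log N}=(1+o(1))\frac{m_\ell}{m_N}.
\end{equation}
For the square and $1\ll\lambda\ll\log N$, the bounds \eqref{eq:ding} are thus replaced by
\[
\P(M_N\le m_N-\lambda)=\exp\big(-(4\sigma+o(1))\,e^{\sqrt{\pi/8}\,\lambda}\big).
\]
The constant $\sigma$ does not depend on the direction of the boundary relative to the lattice. It is expressed in \eqref{eq:sigma} through the critical multiplicative chaos on large half-discs. We do not compute its numerical value.

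As an application we describe the maximum under the conditioning. Without conditioning, the limit law of $X_N/N$ has a density on $D$, see \cite{BL18}.

\begin{theorem}
\label{thm:conditioned}
Let $D$ be a bounded Lipschitz domain and set $\theta=\beta\sigma|\partial D|N/\ell$. In the regime \eqref{eq:regime} and under $\P(\,\cdot\mid M_N\le m_\ell)$,
\begin{equation}
\label{eq:conditioned}
\big(X_N/N,\ \theta\,(m_\ell-M_N)\big)\to(X,Y)\qquad\text{in law},
\end{equation}
where $X$ has law $|dz|/|\partial D|$ on $\partial D$, and $Y$ is an independent exponential variable with mean one. Moreover, the conditional laws of $\log(\dist(X_N,N\partial D)/\ell)$ are tight.
\end{theorem}

\subsection{Additional results}

The exponent $\beta$ is specific to boundaries of dimension one. Let $B(z,\rho)$ be the open disc with centre $z$ and radius $\rho$, and let $\cN(\Gamma,\rho)$ be the least number of discs of radius $\rho$ needed to cover $\Gamma\subseteq\R^2$. Set $\rho_D=1+\diam D$. The set $D$ satisfies the two-sided corkscrew condition if there is $c_0>0$ such that, for all $z\in\partial D$ and $0<\rho\le\rho_D$,
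\begin{equation}
\label{eq:corkscrew}
\text{each of $B(z,\rho)\cap D$ and $B(z,\rho)\setminus D$ contains a disc of radius $c_0\rho$.}
\end{equation}
This holds for bounded Lipschitz domains, and for quasidiscs such as the Koch snowflake.

\begin{theorem}
\label{thm:rough}
Let $D$ be a non-empty bounded open set satisfying \eqref{eq:corkscrew}. There are constants $c,C,\ell_0>0$, depending only on $D$, such that for $\ell_0\le\ell\le N$,
\begin{equation}
\label{eq:rough}
c\,\cN(\partial D,\ell/N)\le-\log\P(M_N\le m_\ell)\le C\,\cN(\partial D,\ell/N).
\end{equation}
\end{theorem}

For the Koch snowflake, $\cN(\partial D,\rho)$ is of order $\rho^{-\delta}$ with $\delta=\log4/\log3$. Hence $-\log\P(M_N\le m_N-\lambda)$ is of order $e^{\delta\beta\lambda}$, uniformly for large $N$ and $0\le\lambda\le m_N/2$.

\subsection{The Gibbs--Markov property and the critical multiplicative chaos}
\label{ssec:background}

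We collect the facts about the Gaussian Free Field on which the proofs rest. The field $h^V$ has density proportional to $e^{-\cE(\psi)/2}$ on the space of functions $\psi$ vanishing outside $V$. Here
\[
\cE(\psi)=\frac14\sum_{\{x,y\}}(\psi_x-\psi_y)^2,
\]
with the sum taken over the edges of $\Z^2$. For $U\subseteq V$, the Gibbs--Markov property is the decomposition
\begin{equation}
\label{eq:GM}
h^V=h^U+\varphi
\end{equation}
into independent fields. We call $\varphi$ the coarse field. It is a standard Gaussian vector in the space $\cH$ of functions which vanish outside $V$ and are harmonic on $U$, equipped with the inner product $\cE$. Its covariance $G^V-G^U$ has non-negative entries. If $U$ is a union of sets $U_i$ at mutual distance greater than $1$, then $h^U$ is the sum of independent fields $h^{U_i}$.

By Pitt's theorem \cite{Pitt}, decreasing events of a Gaussian vector with non-negative covariances are positively correlated. We refer to this as the FKG inequality. It applies to both $h^V$ and $\varphi$.

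Next, there is an absolute constant $C$ such that, for every $t\ge1$, all $r$ large enough depending on $t$, and every $U\subseteq\Z^2$ contained in a disc of radius $r$,
\begin{equation}
\label{eq:right-tail}
\P\big(\max_U h^U>m_r+t\big)\le Cte^{-\alpha t}.
\end{equation}
For boxes this is \cite[Theorem 1.4]{DZ}. The general case follows from \eqref{eq:GM} with $V$ a box containing $U$, because at the maximiser of $h^U$ the field $\varphi$ is non-negative with conditional probability at least $1/2$.

Finally we recall the results of Biskup and Louidor, which cover in particular every bounded Lipschitz domain $H$. Write $d_\infty$ for the $\ell^\infty$-distance. A sequence $H_N\subseteq\{x\in\Z^2\colon d_\infty(x/N,H^c)>1/N\}$ is admissible if, for each $\delta>0$, it eventually contains $\{x\in\Z^2\colon d_\infty(x/N,H^c)>\delta\}$. For such a sequence, the point process $\sum_{x\in H_N}\delta_{(x/N,\,h^{H_N}_x-m_N)}$ on $H\times\R$ converges in law to a cluster process \cite[Corollary 2.2]{BL18}. The points of a cluster share one spatial position. The highest points of the clusters form a Poisson process with random intensity $Z^H(dx)\otimes e^{-\alpha t}dt$.

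Almost surely, the measure $Z^H$ is finite, charges every non-empty open subset of $H$, and does not charge a given Lebesgue null set \cite[Theorem 2.1]{BL20}. For every similarity $T$ with ratio $a$ which preserves orientation, we have by \cite[Theorem 2.5]{BL20}
\begin{equation}
\label{eq:covariance}
Z^{TH}(T\,\cdot\,)\stackrel{d}{=}a^4Z^H(\cdot).
\end{equation}
The convergence of the point process and \eqref{eq:right-tail} give, for $s\in\R$ and every convex open set $W$ with $\overline W\subseteq H$,
\begin{equation}
\label{eq:BL}
\P\big(h^{H_N}\le m_N+s\text{ on }H_N\cap NW\big)\to\E\big[e^{-\alpha^{-1}e^{-\alpha s}Z^H(W)}\big].
\end{equation}
The same formula holds for $W=H$, see \cite[Section 1]{BL18}.

We need \eqref{eq:BL} for sets with varying position and orientation. Let $H^{+\eta}=H+B(0,\eta)$ and $H^{-\eta}=\{x\colon\dist(x,H^c)>\eta\}$. Given maps $T_j\colon\R^2\to\R^2$, we say that sets $U_j\subseteq\Z^2$ approximate $H$ if, for each $\eta>0$ and all large $j$,
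\[
\Z^2\cap T_j^{-1}H^{-\eta}\subseteq U_j\subseteq T_j^{-1}H^{+\eta}.
\]

\begin{lemma}
\label{lem:local}
Let $H$ and $W$ be non-empty bounded convex open sets with $\overline W\subseteq H$. Let $T_jx=O_j(x-y_j)/\ell_j$, where the $O_j$ are rotations, $y_j\in\R^2$ and $\ell_j\to\infty$. If $U_j$ and $A_j$ approximate $H$ and $W$ respectively, and $s_j\to s$, then
\[
\P\big(h^{U_j}\le m_{\ell_j}+s_j\text{ on }A_j\big)\to\E\big[e^{-\alpha^{-1}e^{-\alpha s}Z^H(W)}\big].
\]
\end{lemma}

\begin{proof}
It suffices to show that each subsequence has a further subsequence along which the claim holds. We may thus assume that $O_j$ converges, and then that it is constant, since $H$ is bounded. By \eqref{eq:covariance} we may rotate and translate the pair $(H,W)$. Rounding $y_j$ to a lattice point does not affect the approximation. This reduces the claim to the case $0\in H$ and $T_jx=x/\ell_j$.

By convexity, $H^{+\eta}\subseteq(1+C\eta)H$. Hence there are integers $N_j=(1+o(1))\ell_j$ with $U_j+B(0,2)\subseteq N_jH$. Along a subsequence on which $N_j$ is strictly increasing, the sets $H_{N_j}=U_j$ are part of an admissible sequence, and $m_{N_j}-m_{\ell_j}\to0$. Now apply \eqref{eq:BL} to $(W^{+\eta},s-\eta)$ and to $(W^{-\eta},s+\eta)$, and let $\eta\to0$. The two bounds have the same limit because $Z^H(\partial W)=0$ almost surely.
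\end{proof}

\subsection{Notation}

From now on $V=D_N$. For $x\in\R^2$ we write $d(x)=\dist(x,N\partial D)$, and we fix a point $\bar x\in N\partial D$ with $|x-\bar x|=d(x)$. Sums and maxima over subsets of $\R^2$ run over their lattice points. For $A\subseteq\R^2$ and a function or constant $u$, we call
\[
\Lambda(A,u)=-\log\P(h_x\le u_x\text{ for all }x\in A\cap V)
\]
the cost of $A$ at level $u$. The FKG inequality says that
\begin{equation}
\label{eq:FKG}
\Lambda(A\cup A',u)\le\Lambda(A,u)+\Lambda(A',u).
\end{equation}
By \eqref{eq:constants}, we have $m_{ar}-m_r\to\beta^{-1}\log a$ as $r\to\infty$, locally uniformly in $a>0$, and
\begin{equation}
\label{eq:m-increments}
\frac1{2\beta}\log\frac{r'}{r}\le m_{r'}-m_r\le\frac1\beta\log\frac{r'}{r},\qquad 3\le r\le r'.
\end{equation}
Simple random walk is denoted by $(S_k)_{k\ge0}$, with law $P_x$ and expectation $E_x$ when it starts at $x$. The letters $c,C$ stand for positive constants which may change from line to line. They may depend on $D$, but never on $N$ or $\ell$.

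\section{Relation to the Liouville model with Dirichlet boundary conditions}

Up to a constant factor, $Z^D$ has the law of the critical Liouville measure of the continuum Gaussian Free Field on $D$ with zero boundary conditions \cite[Theorem 2.9]{BL20}. Thus $\E[e^{-tZ^D(D)}]$ is the partition function of a massless Liouville model with Dirichlet boundary conditions at the critical parameter. Theorem \ref{thm:main} gives its behaviour for large $t$.

\begin{corollary}
\label{cor:liouville}
Let $D$ be a bounded Lipschitz domain. As $t\to\infty$ and $s\to0$,
\begin{align}
\label{eq:laplace}
-\log\E[e^{-tZ^D(D)}]&=(1+o(1))\,\sigma|\partial D|\,(\alpha t)^{1/4},\\
\label{eq:small-ball}
-\log\P(Z^D(D)\le s)&=(1+o(1))\,3\Big(\frac{\sigma|\partial D|}{4}\Big)^{4/3}\Big(\frac{\alpha}{s}\Big)^{1/3}.
\end{align}
\end{corollary}

\begin{proof}
The largest admissible sequence $D_N$ satisfies \eqref{eq:DN}. Given $t_j\to\infty$, define $\lambda_j$ by $e^{\alpha\lambda_j}=\alpha t_j$. By \eqref{eq:BL} with $W=H=D$, we can choose $N_j$ such that $\lambda_j/m_{N_j}\to0$ and
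\[
\big|\log\P(M_{N_j}\le m_{N_j}-\lambda_j)-\log\E[e^{-t_jZ^D(D)}]\big|\le1 .
\]
Since $e^{\beta\lambda_j}=(\alpha t_j)^{1/4}$, we obtain \eqref{eq:laplace} from \eqref{eq:main-lambda}. For a random variable $Z\ge0$ and $B>0$, de Bruijn's Tauberian theorem \cite[Theorem 4.12.9]{BGT} states that $-\log\E[e^{-tZ}]\sim Bt^{1/4}$ is equivalent to $-\log\P(Z\le s)\sim3(B/4)^{4/3}s^{-1/3}$. This gives \eqref{eq:small-ball}.
\end{proof}

By \eqref{eq:covariance}, the asymptotics \eqref{eq:laplace} says that the free energy on the dilated domain $RD$, at fixed coupling, grows like the perimeter $R|\partial D|$. In the hierarchical model of \cite{HZ} it grows like the area. There the field has average zero, so it cannot be lowered everywhere at once. With Dirichlet boundary conditions it can be lowered cheaply except near the boundary, which therefore carries the cost.

\section{Literature}

The leading order of $M_N$ was found by Bolthausen, Deuschel and Giacomin \cite{BDG}. Tightness of $M_N-m_N$ is due to Bramson and Zeitouni \cite{BZ}, and convergence in law to Bramson, Ding and Zeitouni \cite{BDZ}. Biskup and Louidor \cite{BL18,BL20} described the extremal process in general domains. The rotation invariance of their limit is the reason why $\sigma$ does not depend on a direction.

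The closest earlier work is that of Ding \cite{Ding}, who already attributed the doubly exponential decay to the decoupling of the field near the boundary. His upper bound in \eqref{eq:ding} uses well separated discs along one side of the box and Slepian's inequality. His lower bound uses the FKG inequality for a tiling by boxes of equal size. The two arguments give the exponents $\beta/3$ and $20$. Our proof of Theorem \ref{thm:rough} also uses discs along the boundary and the FKG inequality. The differences are that we pack the discs densely, and that the size of our tiles is proportional to their distance from the boundary.

When $\lambda=m_N$, the event in \eqref{eq:main-lambda} is, up to a change of sign, the presence of a hard wall at height zero on the whole domain. Its cost is of surface order, as shown by Deuschel \cite{Deuschel} and by Deuschel and Giacomin \cite{DG}. Theorem \ref{thm:main} covers the range between this lattice scale problem and the typical fluctuations. A wall which stays away from the boundary has a much smaller cost \cite{BDG}. Fels, Louidor and Wu \cite{FLW} recently found the order of the second term in that problem. Building on \cite{Ding}, they prove doubly exponential bounds, with non-matching exponents, for a field conditioned to have a vanishing weighted average. We do not treat that field. For lower deviations of the maximum of Branching Random Walks we refer to Chen and He \cite{CH}.

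Our method comes from the work of Hofstetter and Zeitouni \cite{HZ}, who do not consider maxima. They obtain the first order asymptotics of the negative exponential moments of the multiplicative chaos of a balanced Branching Random Walk. Their key step is to force the first generations to be uniformly small, at a cost proportional to the number of subtrees below them. The subtrees then contribute independently, and the cost of forcing is negligible when the subtrees are large. We take from \cite[Section 4.1]{HZ} this freezing of the coarse field, the use of Jensen's inequality to absorb the remaining small shift, and the comparison of upper and lower limits which follows. As in \cite[Section 5]{HZ}, convexity under coarse shifts then turns the asymptotics into information on the conditioned field.

Two further ingredients are needed here. One is the reduction to a boundary layer. The other is that the coarse field is frozen on most blocks, except on an event much rarer than the one under study. This reverses the subadditivity inequality, and it is what identifies the limit as an integral over $\partial D$. Counting blocks on which a harmonic average is atypical is a familiar device in the work of Sznitman \cite{Sznitman} on disconnection in higher dimensions.

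Small deviation bounds for the multiplicative chaos of fields with average zero were proved by Lacoin, Rhodes and Vargas \cite{LRV} and by Barashkov, Oikarinen and Wong \cite{BOW}. As in \cite{HZ}, and in contrast to Corollary \ref{cor:liouville}, they concern a cost of volume order.

\section{Asymptotics of the left tail}

This section contains the proofs of Theorem \ref{thm:main} and Theorem \ref{thm:rough}. We assume \eqref{eq:corkscrew} throughout.

The order $N/\ell$ for a Lipschitz domain arises as follows. On a disc whose radius and distance from the boundary are both of order $r\ge\ell$, the maximum is about $m_r$. Lowering the field there by $m_r-m_\ell$ has a cost of order $1+\log^2(r/\ell)$. Each dyadic scale $r$ requires of the order of $N/r$ such discs, so the sum over scales is dominated by $r$ of order $\ell$. To make this precise we first control the coarse field.

\subsection{The coarse field near the boundary}

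\begin{lemma}
\label{lem:coarse}
Let $K\ge1$. There are constants $c,C,r_*>0$, depending only on $D$ and $K$, with the following property. Let $\epsilon\in(0,1/2]$ and $r_*/\epsilon\le r\le\rho_DN$. Let $y_1,\dots,y_n\in\R^2$ satisfy $d(y_i)\le Kr$ and $|y_i-y_j|\ge2r+2$ for $i\ne j$. Set $U_i=V\cap B(y_i,r)$, and write
\begin{equation}
\label{eq:decomposition}
h=\sum_{i=1}^nh^{U_i}+\varphi,\qquad \xi_i=\max_{B(y_i,(1-\epsilon)r)}|\varphi|,
\end{equation}
according to \eqref{eq:GM}. Then
\begin{equation}
\label{eq:coarse}
\E[\xi_i^2]\le C\epsilon^{-3}\quad\text{for all }i,\qquad\text{and}\qquad
\E\Big[\exp\Big(c\,\epsilon^3\sum_{i=1}^n\xi_i^2\Big)\Big]\le e^n .
\end{equation}
\end{lemma}

\begin{proof}
Consider the quadratic forms
\[
q_i(\psi)=\frac1{r^2}\sum_{x\in B(y_i,(1-\epsilon/2)r)}\psi_x^2,\qquad q=\sum_{i=1}^nq_i .
\]
We prove the three estimates
\begin{equation}
\label{eq:three}
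\xi_i^2\le C\epsilon^{-2}q_i(\varphi),\qquad q\le C\cE\ \text{ on }\cH,\qquad \E[q_i(\varphi)]\le C\epsilon^{-1}.
\end{equation}

The function $\varphi^2$ is subharmonic at every lattice point of $B(y_i,r)$, because at such a point $\varphi$ is either harmonic or zero. The exit distribution of $B(x,k)$, for a walk started at $x$, gives mass at most $C/k$ to each point \cite[Lemma 6.3.7]{LL}. It is carried by the points whose distance from $x$ lies in $[k,k+1)$. Averaging the mean value inequality over the integers $k\in[\epsilon r/8,\epsilon r/4]$, we get
\[
\varphi_x^2\le\frac{C}{(\epsilon r)^2}\sum_{y\in B(x,\epsilon r/2)}\varphi_y^2,\qquad x\in \Z^2\cap B(y_i,(1-\epsilon)r).
\]
This gives the first estimate in \eqref{eq:three}.

By \eqref{eq:corkscrew} there is a lattice point $w_i$ with
\begin{equation}
\label{eq:exterior}
B(w_i,c_0r/2)\subseteq B(y_i,(K+1)r)\setminus ND .
\end{equation}
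Let $Q_i$ be a lattice square of side at most $Cr$ which contains the lattice points of $B(y_i,(K+1)r)$. For $\psi\in\cH$ let $\psi^*$ be its average over $Q_i$. The Poincar\'e inequality on $Q_i$ reads
\[
\sum_{x\in Q_i}(\psi_x-\psi^*)^2\le Cr^2\sum_{\text{edges }\{x,y\}\subseteq Q_i}(\psi_x-\psi_y)^2 .
\]
By \eqref{eq:exterior}, $\psi$ vanishes at $cr^2$ or more points of $Q_i$, so the left hand side is at least $cr^2(\psi^*)^2$. Hence the same inequality holds for $\sum_{Q_i}\psi_x^2$, with a larger constant. The $y_i$ are $2r$-separated, so each edge lies in at most $C$ of the squares $Q_i$. Summing over $i$ gives the second estimate.

For the third, fix $x\in V\cap B(y_i,(1-\epsilon/2)r)$, and note that $|x-w_i|\le(K+2)r$. Let $\fa$ be the potential kernel of the walk. It satisfies $E_y[\fa(S_1)]-\fa(y)=\mathbf 1_{y=0}$ and $\fa(y)=\frac2\pi\log(1+|y|)+O(1)$, see \cite[Section 4.4]{LL}. If $y$ is in $V$ or adjacent to $V$, then $|y-w_i|\ge c_0r/4$, and hence $|y-x|\le C|y-w_i|$. For a large enough constant $C'$, the function
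\[
y\mapsto\fa(y-w_i)-\fa(y-x)+C'-G^V(y,x)
\]
is therefore non-negative on the outer boundary of $V$. It is harmonic on $V$ because $w_i\notin V$, so it is non-negative on $V$. For $y\in V\setminus U_i$ we have $|y-x|\ge\epsilon r/2$, and thus $|y-w_i|\le C\epsilon^{-1}|y-x|$. It follows that
\[
G^V(y,x)\le\frac2\pi\log\frac1\epsilon+C\le C\epsilon^{-1},\qquad y\notin U_i .
\]
If $\tau$ is the exit time from $U_i$, then
\[
\E[\varphi_x^2]=G^V(x,x)-G^{U_i}(x,x)=E_x[G^V(S_\tau,x)]\le C\epsilon^{-1}.
\]
Summing over $x$ completes the proof of \eqref{eq:three}.

The bound on $\E[\xi_i^2]$ is now immediate. Diagonalising $q$ on $(\cH,\cE)$, we write $q(\varphi)=\sum_j\gamma_j\zeta_j^2$ with independent standard Gaussian variables $\zeta_j$. By \eqref{eq:three}, $0\le\gamma_j\le C$ and $\sum_j\gamma_j\le Cn/\epsilon$. Since $\E[e^{a\zeta_j^2}]\le e^{2a}$ for $0\le a\le1/4$, we have $\E[e^{c\epsilon q(\varphi)}]\le e^n$ for $c$ small enough. The first estimate in \eqref{eq:three} now gives the exponential bound in \eqref{eq:coarse}.
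\end{proof}

\subsection{A priori bounds: proof of Theorem \ref{thm:rough}}

We begin with the cost of a single disc.

\begin{lemma}
\label{lem:disc}
There is a constant $C$ such that, for every $t\ge2$, all $r\le\rho_DN$ large enough depending on $t$ and $D$, and all $y\in V$ with $d(y)\le4r$,
\begin{equation}
\label{eq:disc-tail}
\P\big(\max_{V\cap B(y,r/2)}h>m_r+t\big)\le Cte^{-\alpha t/2}.
\end{equation}
Fix $t_1\ge2$ for which the right hand side is at most $1/2$. If $r$ is large enough and $y\in V$ satisfies $2r\le d(y)\le4r$, then
\begin{equation}
\label{eq:disc-cost}
\Lambda\big(B(y,r/2),m_r+t_1-a\big)\le C(1+a^2)\qquad\text{for all }a\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:coarse} with $n=1$, $K=4$ and $\epsilon=1/2$. It gives $\P(\xi_1>t/2)\le e^{1-ct^2}$. Together with \eqref{eq:right-tail} for $h^{U_1}$ at height $t/2$, this proves \eqref{eq:disc-tail}.

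Let $\psi_x=a\min\{1,(2-2|x-y|/r)_+\}$. This function equals $a$ on $B(y,r/2)$ and vanishes outside $V$, and $\cE(\psi)\le Ca^2$. Let $F$ be the set of configurations which are at most $m_r+t_1-a$ on $B(y,r/2)$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality,
\[
\frac12\le\P(h-\psi\in F)=\E\big[\mathbf 1_{h\in F}\,e^{-\cE(h,\psi)-\cE(\psi)/2}\big]\le\P(h\in F)^{1/2}e^{\cE(\psi)/2}.
\]
Taking logarithms gives \eqref{eq:disc-cost}.
\end{proof}

Fix $b\ge0$ and let the constants depend on $b$. Set $\kappa=e^{-2\beta(t_1+b)}$ and $r_k=2^k\kappa\ell$ for $k\ge0$. We divide $V$ into the layers
\[
V_0=\{x\in V\colon d(x)\le4r_0\},\qquad V_k=\{x\in V\colon 2r_k<d(x)\le4r_k\},\quad k\ge1 .
\]
For $\ell\le N$, the layer $V_k$ is empty unless $r_k\le\rho_DN$. All sums over $k$ are restricted to this range.

\begin{lemma}
\label{lem:layers}
If $\ell\le N$ is large enough, then for all $k\ge0$ and $\Gamma\subseteq N\partial D$,
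\begin{equation}
\label{eq:layers}
\Lambda\big(\{x\in V_k\colon\bar x\in\Gamma\},m_\ell-b\big)\le C(k+1)^2\,\cN(\Gamma,r_k).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:m-increments} and the choice of $\kappa$,
\[
m_{r_k}+t_1-\beta^{-1}k\log2\le m_{r_0}+t_1\le m_\ell-b .
\]
Hence $\Lambda(B(y,r_k/2),m_\ell-b)\le C(k+1)^2$ for every $y\in V_k$, by \eqref{eq:disc-tail} if $k=0$ and by \eqref{eq:disc-cost} if $k\ge1$. Take a maximal $(r_k/2)$-separated subset of $\{x\in V_k\colon\bar x\in\Gamma\}$. Its points lie within distance $4r_k$ of $\Gamma$, so there are at most $C\cN(\Gamma,r_k)$ of them. The discs of radius $r_k/2$ around them cover the set, and \eqref{eq:FKG} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
Write $\cN(\rho)=\cN(\partial D,\rho)$. Changing $\rho$ by a bounded factor changes $\cN(\rho)$ by a bounded factor. We claim that
\begin{equation}
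\label{eq:covering}
\cN(\rho')\le C\,\frac{\rho}{\rho'}\,\cN(\rho),\qquad0<\rho\le\rho'\le\rho_D .
\end{equation}
A maximal $4\rho'$-separated subset of $\partial D$ has at least $c\cN(\rho')$ points. For each such point $z$, the disc $B(z,\rho')$ contains two discs of radius $c_0\rho'$, one inside $D$ and one outside. Every segment joining these two discs meets $\partial D$. So $\partial D\cap B(z,\rho')$ has an orthogonal projection of length at least $2c_0\rho'$, and at least $c_0\rho'/\rho$ discs of radius $\rho$ are needed to cover it. No disc of radius $\rho$ meets two of the discs $B(z,\rho')$. This proves \eqref{eq:covering}.

The upper bound in \eqref{eq:rough} follows from \eqref{eq:FKG}, Lemma \ref{lem:layers} with $b=0$, and \eqref{eq:covering}:
\[
\Lambda(V,m_\ell)\le C\sum_k(k+1)^2\cN(r_k/N)\le C\sum_k(k+1)^22^{-k}\cN(\kappa\ell/N)\le C\cN(\ell/N).
\]

For the lower bound take a maximal $5\ell$-separated subset of $N\partial D$. It has $n\ge c\cN(\ell/N)$ points. Set $r=c_0\ell/2$. By \eqref{eq:corkscrew}, if $\ell$ is large, then within distance $\ell$ of the $i$-th point there is $y_i\in\Z^2$ with $U_i=\Z^2\cap B(y_i,r)\subseteq V$. Lemma \ref{lem:coarse} applies with $K=2/c_0$ and $\epsilon=1/2$. By Markov's inequality, there is a constant $t_2$ such that
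\begin{equation}
\label{eq:half-bad}
\P\big(\xi_i>t_2\text{ for more than $n/2$ indices }i\big)\le e^{n-ct_2^2n}\le e^{-n}.
\end{equation}
Now use Lemma \ref{lem:local} with $H=B(0,c_0/2)$ and $W=B(0,c_0/4)$. Since $Z^H(W)>0$ almost surely, there is $p>0$ such that for all large $\ell$,
\begin{equation}
\label{eq:one-disc-low}
\P\big(h^{U_i}\le m_\ell+t_2\text{ on }B(y_i,r/2)\big)\le e^{-2p}.
\end{equation}
If $M_N\le m_\ell$, then the event in \eqref{eq:one-disc-low} occurs for every $i$ with $\xi_i\le t_2$. These events are independent of each other and of $\varphi$. Conditioning on $\varphi$ and using \eqref{eq:half-bad}, we obtain
\[
\P(M_N\le m_\ell)\le e^{-n}+(1-e^{-n})e^{-pn}.
\]
The right hand side is less than $1$ for every $n\ge1$ and decays exponentially. It is therefore at most $e^{-cn}$.
\end{proof}

For Lipschitz domains the same estimates show that almost all of the cost comes from the boundary layer
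\[
V^\epsilon=\{x\in V\colon\epsilon\ell\le d(x)\le\ell/\epsilon\}.
\]

\begin{lemma}
\label{lem:apriori}
Let $D$ be a bounded Lipschitz domain and let $b\ge0$. There is a constant $C$, depending only on $D$ and $b$, such that for every small enough $\epsilon>0$ the following bounds hold eventually in the regime \eqref{eq:regime}:
\begin{align}
\label{eq:apriori-all}
\Lambda(V,m_\ell-b)&\le CN/\ell,\\
\label{eq:apriori-outside}
\Lambda(V\setminus V^\epsilon,m_\ell-b)&\le C\epsilon\log^2(1/\epsilon)\,N/\ell .
\end{align}
Moreover, whenever $\Gamma\subseteq N\partial D$ is a union of $n$ arcs of total length $a$,
\begin{equation}
\label{eq:apriori-arcs}
\Lambda\big(\{x\in V^\epsilon\colon\bar x\in\Gamma\},m_\ell-b\big)\le C\big(a/\ell+n\log^3(1/\epsilon)\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\cN(N\partial D,r_k)\le CN/r_k$. By \eqref{eq:layers}, the cost of $V_k$ is at most $C(k+1)^22^{-k}N/\ell$. Summing over $k$ gives \eqref{eq:apriori-all}. Only layers with $k\le C\log(1/\epsilon)$ meet $V^\epsilon$, and $\cN(\Gamma,r_k)\le n+a/r_k$. Summing \eqref{eq:layers} over these layers gives \eqref{eq:apriori-arcs}.

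It remains to prove \eqref{eq:apriori-outside}. The layers which meet $\{d>\ell/\epsilon\}$ satisfy $2^k\ge c/\epsilon$, so their total cost is at most $C\epsilon\log^2(1/\epsilon)N/\ell$. The set $\{x\in V\colon d(x)<\epsilon\ell\}$ is covered by at most $CN/(\epsilon\ell)$ discs of radius $\epsilon\ell/2$ with centres in this set. To each of them we apply \eqref{eq:disc-tail} with $r=\epsilon\ell$ and $t=\beta^{-1}\log(1/\epsilon)-b-1$. Eventually $m_r+t\le m_\ell-b$. Since $\alpha=4\beta$, each disc has cost at most $C\epsilon^2\log(1/\epsilon)$. The claim follows from \eqref{eq:FKG}.
\end{proof}

\subsection{Freezing the coarse field: proof of Theorem \ref{thm:main}}

Let $D$ be a bounded Lipschitz domain, so that $\partial D$ is a finite union of disjoint rectifiable Jordan curves. We first cover most of $\partial D$ by disjoint discs in which it is almost flat.

\begin{lemma}
\label{lem:flat}
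For all small $\rho>0$ there are $\eta=\eta(\rho)>0$, points $z_1,\dots,z_n\in\partial D$ at mutual distance at least $2\rho$, and unit vectors $e_1,\dots,e_n$, such that for $w\in B(z_i,2\rho)$,
\begin{equation}
\label{eq:flat}
(w-z_i)\cdot e_i>\eta\rho\ \implies\ w\in D\ \implies\ (w-z_i)\cdot e_i>-\eta\rho .
\end{equation}
They can be chosen so that, as $\rho\to0$, we have $\eta\to0$ and $2\rho\sum_i\delta_{z_i}\to|dz|$ weakly.
\end{lemma}

\begin{proof}
First fix $\eta>0$. Call $z\in\partial D$ good if \eqref{eq:flat} holds at $z$ for some unit vector, and every point of $\partial D\cap B(z,2\rho)$ is joined to $z$ by a boundary arc of length at most $2(1+\eta)\rho$. The set of good points is closed. Almost every $z$ corresponds to a Lebesgue point of the derivative of the function whose graph describes $\partial D$ near $z$. At such a point $\partial D$ has a tangent, and the ratio of arc to chord tends to $1$. So $z$ is good for all small $\rho$. By dominated convergence, the length of the good set tends to $|\partial D|$.

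On each boundary curve place equally spaced points, with spacing in $(2(1+\eta)\rho,2(1+2\eta)\rho]$ measured by arc length. Shift them along the curve by a uniform random amount, and keep the good ones. The points kept are at mutual distance at least $2\rho$. By taking the expectation of their number $n$, we see that for some choice of the shifts
\[
2\rho n\ge\frac{|\partial D|-o(1)}{1+2\eta}.
\]
Now let $\eta=\eta(\rho)$ tend to $0$ slowly enough that $\liminf2\rho n\ge|\partial D|$. The open arcs of length $2\rho$ centred at the $z_i$ lie in the disjoint discs $B(z_i,\rho)$. Thus they are disjoint and miss only a set of length $o(1)$. This implies the weak convergence.
\end{proof}

Fix a continuous function $f\colon\overline D\to\R$, and set $b=\max|f|$ and $u_x=m_\ell+f(x/N)$. Let $L$ be a large parameter and let
\[
\epsilon=L^{-1/20}.
\]
We take the limit \eqref{eq:regime} with $L$ fixed, and let $L\to\infty$ afterwards. Constants may depend on $D$ and $b$, but not on $L$. The model for one block is the half-disc $H_L$ with the window $W_L$, where
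\begin{align*}
H_L&=\{x\in\R^2\colon|x|<L,\ x_2>0\},\\
W_L&=\{x\in\R^2\colon|x|<(1-2\epsilon)L,\ \epsilon<x_2<1/\epsilon\}.
\end{align*}
Its limiting cost at height $s$ is
\begin{equation}
\label{eq:Phi}
\Phi_L(s)=-\log\E\big[e^{-\alpha^{-1}e^{-\alpha s}Z^{H_L}(W_L)}\big]\in(0,\infty).
\end{equation}
As in \cite{HZ}, Jensen's inequality for the convex function $y\mapsto y^{e^{\alpha\delta}}$ gives
\begin{equation}
\label{eq:jensen}
\Phi_L(s)\le\Phi_L(s-\delta)\le e^{\alpha\delta}\Phi_L(s),\qquad s\in\R,\ \delta\ge0 .
\end{equation}

To construct the blocks, set $r=L\ell$ and apply Lemma \ref{lem:flat} with $\rho=(r+1)/N$. Define
\[
y_i=Nz_i,\qquad U_i=V\cap B(y_i,r),\qquad A_i=V^\epsilon\cap B(y_i,(1-2\epsilon)r).
\]
Then $|y_i-y_j|\ge2r+2$ for $i\neq j$, and we decompose $h$ as in \eqref{eq:decomposition}. By Lemma \ref{lem:flat},
\begin{equation}
\label{eq:riemann}
\frac\ell N\sum_{i=1}^n\delta_{z_i}\to\frac{|dz|}{2L}\quad\text{weakly},\qquad\text{and in particular}\qquad\frac{n\ell}{N}\to\frac{|\partial D|}{2L}.
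\end{equation}
We also have
\begin{equation}
\label{eq:height}
\big|d(x)-(x-y_i)\cdot e_i\big|\le\eta(r+1)=o(\ell),\qquad x\in U_i .
\end{equation}
Indeed, $\bar x\in B(y_i,2r)$, so \eqref{eq:flat} gives $(\bar x-y_i)\cdot e_i\le\eta(r+1)$, which bounds $d(x)$ from below. By \eqref{eq:flat} again, moving from $x$ in the direction $-e_i$ by the distance $(x-y_i)\cdot e_i+\eta(r+1)$ leads to a point outside $ND$, which bounds $d(x)$ from above.

Let $O_i$ be the rotation which sends $e_i$ to $(0,1)$. By \eqref{eq:DN}, \eqref{eq:flat} and \eqref{eq:height}, the sets $U_i$ and $A_i$ approximate $H_L$ and $W_L$ under the maps $x\mapsto O_i(x-y_i)/\ell$. This is true however the index $i$ is chosen along the sequence. Lemma \ref{lem:local} and the continuity of $\Phi_L$ therefore give
\begin{equation}
\label{eq:block-limit}
\Lambda_i(s):=-\log\P\big(h^{U_i}\le m_\ell+s\text{ on }A_i\big)\to\Phi_L(s),
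\end{equation}
uniformly in $i$ and in $s$ in compact sets.

We say that block $i$ is frozen if $|\varphi|\le\epsilon$ on $A_i$. The cost of a block is at most of order $L$. The next lemma shows that keeping the coarse field low costs much less than this per block, whereas unfreezing a fraction $\epsilon$ of the blocks costs much more.

\begin{lemma}
\label{lem:freeze}
If $L$ is large enough, then eventually in the regime \eqref{eq:regime},
\begin{align}
\label{eq:freeze}
\P\big(\varphi\le\epsilon\text{ on }A_1\cup\dots\cup A_n\big)&\ge2^{-n},\\
\label{eq:unfreeze}
\P\big(\text{more than $\epsilon n$ blocks are not frozen}\big)&\le e^{-cL^{3/2}n}.
\end{align}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}
\label{eq:decay}
\max_{A_i}|\varphi|\le\frac{32}{\epsilon^2L}\,\xi_i .
\end{equation}
Fix $x\in A_i$ and set $R=\epsilon r/2$. Let $\tau$ be the exit time from $V\cap B(x,R)\subseteq U_i$. Then $\varphi_x=E_x[\varphi_{S_\tau}]$ and $S_\tau\in B(y_i,(1-\epsilon)r)$. Since $\varphi$ vanishes outside $V$,
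\[
|\varphi_x|\le\xi_i\,P_x(|S_\tau-x|\ge R).
\]
We bound this probability by a gambler's ruin argument. Let $v(w)=(w-y_i)\cdot e_i+2\ell$. By \eqref{eq:height}, eventually $v(x)\le4\ell/\epsilon$ and $0\le v(S_\tau)\le v(x)+R+1$. For every unit vector $e_i$, the processes $v(S_k)$ and $|S_k-x|^2-2(v(S_k)-v(x))^2$ are martingales. They are bounded up to time $\tau$, so optional stopping gives
\[
E_x\big[|S_\tau-x|^2\big]=2E_x\big[v(S_\tau)^2\big]-2v(x)^2\le2(R+1)\,v(x).
\]
Hence $P_x(|S_\tau-x|\ge R)\le4v(x)/R\le32/(\epsilon^2L)$, which proves \eqref{eq:decay}.

By \eqref{eq:decay}, a block which is not frozen has $\xi_i>\epsilon^3L/32$. We apply Lemma \ref{lem:coarse} with $K=1$. The first bound in \eqref{eq:coarse} shows that a given block fails to be frozen with probability at most $C\epsilon^{-9}L^{-2}\le1/2$. The FKG inequality for $\varphi$ then gives \eqref{eq:freeze}. The second bound in \eqref{eq:coarse} and Markov's inequality show that the probability in \eqref{eq:unfreeze} is at most $\exp(n-c\epsilon^{10}L^2n)$. Since $\epsilon^{10}L^2=L^{3/2}$, this proves \eqref{eq:unfreeze}.
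\end{proof}

We can now compare the cost of the whole domain with the sum of the costs of the blocks. Set
\[
J_L=\frac1{2L}\int_{\partial D}\Phi_L(f(z))\dz .
\]

\begin{proposition}
\label{prop:additive}
If $L$ is large enough, then along every sequence in the regime \eqref{eq:regime},
\begin{equation}
\label{eq:additive}
(1-C\epsilon)J_L\le\liminf\frac\ell N\Lambda(V,u)\le\limsup\frac\ell N\Lambda(V,u)\le(1+C\epsilon)J_L+C\epsilon\log^2L .
\end{equation}
\end{proposition}

\begin{proof}
By uniform continuity of $f$, eventually $|u_x-m_\ell-f(z_i)|\le\epsilon$ for all $i$ and all $x\in A_i$. Write $A=A_1\cup\dots\cup A_n$.

We start with the upper bound. Suppose that $\varphi\le\epsilon$ on $A$, and that $h^{U_i}\le m_\ell+f(z_i)-2\epsilon$ on $A_i$ for every $i$. Then $h\le u$ on $A$. By independence and \eqref{eq:freeze},
\[
\Lambda(A,u)\le n\log2+\sum_{i=1}^n\Lambda_i(f(z_i)-2\epsilon).
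\]
Using \eqref{eq:block-limit}, \eqref{eq:jensen} and \eqref{eq:riemann}, we deduce
\begin{equation}
\label{eq:cost-blocks}
\limsup\frac\ell N\Lambda(A,u)\le\frac CL+e^{2\alpha\epsilon}J_L .
\end{equation}
Let $\Gamma$ be obtained from $N\partial D$ by removing the $n$ disjoint arcs of length $2(1-3\epsilon)r$ centred at the $y_i$. It consists of at most $n+C$ arcs, and by \eqref{eq:riemann} its length is $(3\epsilon+o(1))|\partial D|N$. If $x\in V^\epsilon$ and $\bar x$ lies in the $i$-th removed arc, then
\[
|x-y_i|\le(1-3\epsilon)r+\ell/\epsilon<(1-2\epsilon)r,
\]
so $x\in A_i$. Thus $V\setminus A$ is contained in the union of $V\setminus V^\epsilon$ and $\{x\in V^\epsilon\colon\bar x\in\Gamma\}$. Since $u\ge m_\ell-b$, the bounds \eqref{eq:apriori-outside} and \eqref{eq:apriori-arcs} give
\[
\limsup\frac\ell N\Lambda(V\setminus A,u)\le C\Big(\epsilon\log^2L+\epsilon+\frac{\log^3L}{L}\Big)\le C\epsilon\log^2L .
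\]
Together with \eqref{eq:cost-blocks} and \eqref{eq:FKG}, this proves the upper bound.

For the lower bound, suppose that $h\le u$ on $V$. Then $h^{U_i}\le m_\ell+f(z_i)+2\epsilon$ on $A_i$ for every frozen block $i$. The set of frozen blocks is determined by $\varphi$, which is independent of the fields $h^{U_i}$. Conditioning on $\varphi$ and using \eqref{eq:unfreeze}, we get
\begin{equation}
\label{eq:reverse}
e^{-\Lambda(V,u)}\le e^{-cL^{3/2}n}+\max_I\ \exp\Big(-\sum_{i\in I}\Lambda_i(f(z_i)+2\epsilon)\Big),
\end{equation}
where the maximum is over the sets $I\subseteq\{1,\dots,n\}$ with $|I|\ge(1-\epsilon)n$. By \eqref{eq:jensen}, the numbers $\Phi_L(f(z_i))$ differ from one another by a factor of at most $e^{2\alpha b}$. Hence, for every such $I$,
\[
\sum_{i\in I}\Phi_L(f(z_i)+2\epsilon)\ge e^{-2\alpha\epsilon}\big(1-\epsilon e^{2\alpha b}\big)\sum_{i=1}^n\Phi_L(f(z_i)).
\]
We insert this in \eqref{eq:reverse}, and use \eqref{eq:block-limit} and \eqref{eq:riemann} to obtain
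\[
\liminf\frac\ell N\Lambda(V,u)\ge\min\big\{c\sqrt L,\ (1-C\epsilon)J_L\big\}.
\]
By \eqref{eq:apriori-all}, the left hand side is bounded by a constant independent of $L$. For large $L$ the minimum must therefore equal its second entry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The two middle terms in \eqref{eq:additive} are finite and do not depend on $L$. Letting $L\to\infty$ gives
\[
\limsup_{L\to\infty}J_L\le\liminf\frac\ell N\Lambda(V,u)\le\limsup\frac\ell N\Lambda(V,u)\le\liminf_{L\to\infty}J_L .
\]
So $J_L$ converges to a finite limit, and
\begin{equation}
\label{eq:limit}
\frac\ell N\Lambda(V,u)\to\lim_{L\to\infty}J_L .
\end{equation}
Taking for $f$ the constant $s$, we see that the limits
\begin{equation}
\label{eq:sigma}
\sigma(s)=\lim_{L\to\infty}\frac{\Phi_L(s)}{2L},\qquad\sigma=\sigma(0),
\end{equation}
exist, and that $(\ell/N)\Lambda(V,m_\ell+s)\to\sigma(s)|\partial D|$. The function $\Phi_L$ does not involve $D$, so neither does $\sigma(s)$. Theorem \ref{thm:rough} and the bound $\cN(\partial D,\rho)\ge c/\rho$ show that $\sigma>0$.

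To identify $\sigma(s)$, define $\ell'$ by $m_{\ell'}=m_\ell+s$. Then $\ell'/\ell\to e^{\beta s}$, and the pairs $(N,\ell')$ are again in the regime \eqref{eq:regime}. Therefore
\[
\frac\ell N\Lambda(V,m_\ell+s)=\frac{\ell}{\ell'}\cdot\frac{\ell'}{N}\Lambda(V,m_{\ell'})\to e^{-\beta s}\sigma|\partial D|,
\]
that is, $\sigma(s)=\sigma e^{-\beta s}$. For general $f$ we have $0\le\Phi_L(f(z))\le\Phi_L(-b)$, and $\Phi_L(-b)/L$ is bounded as $L\to\infty$. By dominated convergence,
\[
J_L\to\sigma\int_{\partial D}e^{-\beta f(z)}\dz .
\]
With \eqref{eq:limit} this proves \eqref{eq:main}, and \eqref{eq:main-lambda} follows by \eqref{eq:ell-lambda}.
\end{proof}

\section{Position and height of the conditioned maximum}

We prove Theorem \ref{thm:conditioned} by differentiating \eqref{eq:main} with respect to $f$, which is possible by convexity. The distribution function
\[
F(v)=\P(h_x\le v_x\text{ for all }x\in V),\qquad v\in\R^V,
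\]
is positive and continuously differentiable, because $(h_x)_{x\in V}$ is a non-degenerate Gaussian vector. It is log-concave, because marginals of log-concave functions are log-concave \cite{Prekopa}. For $w\in\R$ we define a measure $\mu_w$ on $V$ by
\[
\mu_w(x)=\frac{\partial\log F}{\partial v_x}(w,\dots,w).
\]
By conditioning on $h_x=w$, we see that
\begin{equation}
\label{eq:joint-density}
\P(X_N=x,\ M_N\in dw)=\mu_w(x)\,\P(M_N\le w)\,dw .
\end{equation}

\begin{lemma}
\label{lem:derivative}
Let $D$ be a bounded Lipschitz domain and let $f\colon\overline D\to\R$ be continuous. In the regime \eqref{eq:regime},
\begin{equation}
\label{eq:derivative}
\frac\ell N\sum_{x\in V}f(x/N)\,\mu_{m_\ell}(x)\to\beta\sigma\int_{\partial D}f(z)\dz .
\end{equation}
Moreover, for all $A\subseteq V$ and $w\in\R$,
\begin{equation}
\label{eq:mu-bound}
\mu_w(A)\le\Lambda(A,w-1).
\end{equation}
\end{lemma}

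\begin{proof}
For $\psi\in\R^V$, the function $t\mapsto\Lambda(V,w-t\psi)$ is convex, and its derivative at $0$ is $\sum_x\psi_x\mu_w(x)$. Take $w=m_\ell$ and $\psi_x=f(x/N)$. By Theorem \ref{thm:main}, for every $t\in\R$,
\[
\frac\ell N\Lambda(V,m_\ell-t\psi)\to\sigma\int_{\partial D}e^{\beta tf(z)}\dz .
\]
The derivative of a convex function lies between its left and right difference quotients. Since the limit is differentiable, the derivatives at $0$ converge, and this is \eqref{eq:derivative}.

Now take $\psi=\mathbf 1_A$. Convexity gives $\mu_w(A)\le\Lambda(V,w-\mathbf 1_A)-\Lambda(V,w)$. The event $\{h\le w-\mathbf 1_A\text{ on }V\}$ is the intersection of $\{h\le w\text{ on }V\}$ and $\{h\le w-1\text{ on }A\}$. The FKG inequality therefore yields \eqref{eq:mu-bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conditioned}]
Write $\P^*=\P(\,\cdot\mid M_N\le m_\ell)$ and $Y_N=\theta(m_\ell-M_N)$. For $t\ge0$ set $w_t=m_\ell-t/\theta$ and $Q(t)=\P^*(Y_N\ge t)$. By \eqref{eq:joint-density},
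\begin{equation}
\label{eq:conditional-density}
\P^*(X_N=x,\ Y_N\in dt)=\theta^{-1}\mu_{w_t}(x)\,Q(t)\,dt .
\end{equation}
Fix $T>0$. Since $\theta\to\infty$, we have $w_t=m_{\ell_t}$ with $\ell_t/\ell\to1$ uniformly in $t\in[0,T]$. As \eqref{eq:derivative} holds along every sequence in the regime \eqref{eq:regime}, it follows that
\begin{equation}
\label{eq:uniform}
\theta^{-1}\sum_{x\in V}f(x/N)\,\mu_{w_t}(x)\to\frac1{|\partial D|}\int_{\partial D}f(z)\dz,\qquad\text{uniformly in }t\in[0,T].
\end{equation}
Summing \eqref{eq:conditional-density} over $x$ gives $-(\log Q)'(t)=\theta^{-1}\mu_{w_t}(V)$. This tends to $1$ by \eqref{eq:uniform} with $f=1$. Since $Q(0)=1$, we get $Q(t)\to e^{-t}$ uniformly on $[0,T]$. Integrating \eqref{eq:conditional-density}, we conclude that
\[
\E^*\big[f(X_N/N)\,\mathbf 1_{Y_N\le T}\big]\to\frac{1-e^{-T}}{|\partial D|}\int_{\partial D}f(z)\dz
\]
for every continuous $f$ and every $T>0$. This proves \eqref{eq:conditioned}.

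Finally, we eventually have $w_t-1\ge m_\ell-2$ for all $t\in[0,T]$. By \eqref{eq:conditional-density} and \eqref{eq:mu-bound},
\[
\P^*(X_N\notin V^\epsilon)\le Q(T)+T\theta^{-1}\Lambda(V\setminus V^\epsilon,m_\ell-2).
\]
We take $T=\log(1/\epsilon)$ and apply \eqref{eq:apriori-outside} with $b=2$. For all small $\epsilon>0$ this gives
\[
\limsup\P^*\big(d(X_N)/\ell\notin[\epsilon,1/\epsilon]\big)\le C\epsilon\log^3(1/\epsilon).
\]
The right hand side tends to $0$ with $\epsilon$, which proves the tightness.
\end{proof}

\end{document}
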